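# The ADE classification of quantum $az+b$-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum $az+b$-group has a multiplicative unitary of the form $F(ab^{-1}\otimes b)\,\chi(b^{-1}\otimes1,1\otimes a)$, where $F$ is a special function on a self-dual group $\mathbb R\times K$ with $K$ finite. We determine all modular multiplicative unitaries of this form for which $F$ has no period, without assuming continuity or asymptotic behaviour. They are indexed by the simply laced Dynkin diagrams. Type $A$ consists of the known quantum dilogarithms. Type $D$ forms a discrete series, which includes the parameter values of the quantum $ax+b$-group. There are three exceptional solutions. Each solution gives a locally compact quantum group, and we compute its Haar weights and its scaling constant, which is never trivial.

## 1. Introduction

In [VD], Van Daele constructed the Haar weights on the quantum $az+b$-group of Woronowicz [W3] and on the quantum $ax+b$-group of Woronowicz and Zakrzewski [W-Z]. These were the first locally compact quantum groups, in the sense of [K-V], whose Haar weights are not invariant under the scaling group. Each rests on one special function. Each is constructed for a discrete set of parameters only: $q=e^{\pi i/n}$ in the first case and $\theta=\pi/(2k+3)$ in the second. One would like to know where these conditions come from, and which other quantum groups of this kind exist.

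The multiplicative unitary of the $az+b$-group is
$$W=F(ab^{-1}\otimes b)\,\chi(b^{-1}\otimes1,1\otimes a).\tag{1.1}$$
Here $a,b$ is a Weyl pair for a bicharacter $\chi$ on $\mathbb R\times\mathbb Z_{2n}$. We allow any finite abelian group $K$ in place of $\mathbb Z_{2n}$ and ask for all possible functions $F$.

**1.1 Theorem.** *Let $F:\mathbb R\times K\to\mathbb T$ be measurable, without non-zero period. Then $W$ is a modular multiplicative unitary if and only if, up to the trivial changes listed in 2.1, $F$ is one of the functions $F_X$ of definition 3.1, where $X$ is a simply laced Dynkin diagram. In each case we get a locally compact quantum group. Its right Haar weight $\psi$ and scaling group $\tau$ satisfy $\psi\circ\tau_t=e^{2\pi Q^2t}\psi$, with $Q>0$ as in the table.*

| $X$ | $K$ | $Q^2$ |
|---|---|---|
| $A_{N-1}$, $N\ge1$ | $\mathbb Z_N$ | varies with one real parameter |
| $D_{n+2}$, $n\ge2$ | $\mathbb Z_2^2$ for $n$ even, $\mathbb Z_4$ for $n$ odd | $1/n$ |
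| $E_6$ | $\mathbb Z_3$ | $1/6$ |
| $E_7$ | $\mathbb Z_2$ | $1/12$ |
| $E_8$ | $0$ | $1/30$ |

For $K=0$, the theorem says that besides Faddeev's quantum dilogarithms there is exactly one more solution:
$$\log F(x)=-\int_{\mathbb R-i0}\frac{\sinh(30\pi Qw)\,e^{2\pi iwx}}{4\sinh(6\pi Qw)\sinh(10\pi Qw)\sinh(15\pi Qw)}\,\frac{dw}{w},\qquad Q=\frac1{\sqrt{30}}.$$

Let us place this among earlier results. The functions of type $A$ are known. For $N=1$ they are due to Faddeev [F], with the pentagon identity proved in [W2] and [F-K-V]; the associated quantum group is studied by Ip [I]. For larger $N$ they occur in the work of Woronowicz [W3], Sołtan [So], and Andersen and Kashaev [A-K]. The last paper also introduced quantum dilogarithms over a group with a Gaussian, and we use that language. Recent constructions of Haar weights in higher rank, such as [D-J-M], are built from Faddeev's function.

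Functions with the same zeros and poles as ours appear in physics, as partition functions on lens spaces [D] and on Seifert manifolds [C-K-W]. The integral identity in 3.4 is what mirror symmetry predicts there. To our knowledge, the classification is new, even for $K=0$. So are the exceptional quantum groups and the series $D$ in its full range.

The paper is organized as follows. In section 2 we translate the pentagon equation and the antipode into conditions on $F$. In section 3 we construct the functions $F_X$, and in section 4 the Haar weights, by the trace method of [VD]. The converse occupies the next two sections. In section 5 we show that any solution is meromorphic and satisfies a difference equation. In section 6 we count its poles and arrive at the Dynkin diagrams. Section 7 contains some comments.

We now fix the *basic notions*. Let $\Gamma=\mathbb R\times K$. For $x=(t,k)$ put $\langle x\rangle=e^{i\pi t^2}\langle k\rangle$. We assume that $k\mapsto\langle k\rangle\in\mathbb T$ is even and that
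$$\langle x,y\rangle=\langle x+y\rangle\langle x\rangle^{-1}\langle y\rangle^{-1}$$
is a non-degenerate bicharacter. We call $\langle\cdot\rangle$ the Gaussian. Up to scaling of $t$ and complex conjugation, every non-degenerate symmetric bicharacter on $\Gamma$ arises in this way.

Both functions extend holomorphically to $\Gamma_{\mathbb C}=\mathbb C\times K$. We identify $\mathbb C$ with $\mathbb C\times\{0\}$. The symbols $\operatorname{Re}z$, $\operatorname{Im}z$, $\bar z$ and $e^{\alpha z}$ refer to the first coordinate, and we call $\operatorname{Im}z$ the *height* of $z$.

All integrals include the sum over $K$, with weight $|K|^{-1/2}$. Put $\varrho=i|K|^{1/2}/2\pi$. If $\phi$ has a simple pole at $0$ with residue $\varrho$, then
$$\int_{\text{above }0}\phi\,\psi=\psi(0)+\int_{\text{below }0}\phi\,\psi .$$
We write $\mathcal G$ for the span of the functions $e^{-at^2+bt}h(k)$ with $\operatorname{Re}a>0$, and $\hat\theta(w)=\int\theta(x)\langle w,x\rangle\,dx$.

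A multiplicative unitary $W$ on $\mathcal H\otimes\mathcal H$ is *modular* [S-W1] if there are positive non-singular operators $P,\hat P$ and a unitary $\widetilde W$ such that $W$ commutes with $\hat P\otimes P$ and
$$(x\otimes u|W|z\otimes y)=(\bar z\otimes Pu|\widetilde W|\bar x\otimes P^{-1}y).$$
We use the following results of [W1], [S-W1] and [S-W2] about such a unitary.

- On the von Neumann algebra generated by the second leg, there is a normal anti-automorphism $R$ that flips $\Delta(x)=W(x\otimes1)W^*$.
- The group $\tau'_t=\operatorname{Ad}P^{2it}$ satisfies $\tau'_{i/2}((\omega\otimes\iota)W)=R((\omega\otimes\iota)W^*)$.
- Group-like unitaries are fixed by $\tau'$ and inverted by $R$.
- The corresponding statements hold for the first leg, with $\hat P$ and $\hat R$, and $(\hat R\otimes R)W=W$.

## 2. The multiplicative unitary and its antipode

We write the Weyl pair $a,b$ additively as $p,q$. On $\mathcal H=L^2(\Gamma)$, let $X_u=\langle u,q\rangle$ be multiplication by $\langle u,\cdot\rangle$, and let $Y_u=\langle u,p\rangle$ be given by $(Y_u\xi)(x)=\xi(x+u)$. Put $f(p\pm q)=\langle q\rangle^{\mp1}f(p)\langle q\rangle^{\pm1}$, so that
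$$\langle u,p\pm q\rangle=\langle u\rangle^{\pm1}X_{\pm u}Y_u .$$
For $\xi,\eta\in\mathcal G$, the number $(\xi|f(p+q)g(p)\eta)$ is the integral of $f\otimes g$ against a kernel with Gaussian decay. We will use this several times.

Define $A$ by $\langle u,A\rangle=\langle u,p-q\rangle\otimes X_u$, and let $(\chi\xi)(x,y)=\xi(x,y-x)$. Then (1.1) reads $W=F(A)\chi$.

**2.1 Definition.** A measurable function $F:\Gamma\to\mathbb T$ is *admissible* if it has no non-zero period and $W$ is a modular multiplicative unitary. The following *trivial changes* preserve $W$ up to unitary equivalence:

- replacing $F(x)$ by $F(-x)$;
- applying an isomorphism to $K$;
- for $k\in K$ with $2k=0$, replacing $\langle x\rangle$ by $\langle x\rangle\langle x,k\rangle$ and $F(x)$ by $F(x+k)$.

**2.2 Proposition.** *$W$ is multiplicative if and only if*
$$F(p)F(q)=F(q)F(p+q)F(p).\tag{P}$$

**Proof:** The unitary $\chi$ is multiplicative. Conjugation by $\chi$ fixes $q_1$ and $p_2$, and sends $q_2$ to $q_2-q_1$ and $p_1$ to $p_1+p_2$. Move all factors $\chi$ to the right in $W_{23}W_{12}=W_{12}W_{13}W_{23}$. We get (P) for the pair $(A_{23},A_{12})$, which is a multiple of $(p,q)$. ∎

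Write $F_s=F(\cdot+s)$. Conjugating (P) by $X_{-s}$, we find
$$F(q)^{-1}F_s(p)F(q)=F_s(p+q)F_s(p).\tag{2.1}$$

**2.3 Proposition.** *Suppose that $F$ satisfies (P) and has no non-zero period. Then there is $\zeta\in\mathbb T$ with*
$$F(x)F(-x)=\zeta\langle x\rangle,\tag{I}$$
*and each leg of $W$ generates $\mathcal B(\mathcal H)$.*

**Proof:** There is an anti-automorphism of $\mathcal B(\mathcal H)$ that exchanges $f(p)$ and $f(p+q)$ and sends $f(q)$ to $f(-q)$. It fixes the right hand side of (2.1). Hence $F(q)F(-q)\langle q\rangle^{-1}$ commutes with all $F_s(p)$. The translates of $F$ generate $L^\infty(\Gamma)$, and (I) follows.

By (I), $F_y/F$ is constant only for $y=0$. So the functions $F_s/F$ also generate $L^\infty(\Gamma)$. Let $1\otimes T$ commute with $W$. Conjugating by $X_{-s}\otimes1$, we see that it commutes with all $F_s(A)\chi$. Then it commutes with all $\langle u,A\rangle$ and with $\chi$, so $T$ is scalar. For the first leg, conjugate by $1\otimes Y_s$. ∎

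Let $G$ and $G^\sharp$ be the inverse Fourier transforms of $F$ and $\bar F$, so that $F(x)=\int G(u)\langle u,x\rangle\,du$ as tempered distributions.

**2.4 Proposition.** *If $F$ is admissible, there is $c\in\Gamma_{\mathbb C}$ with*
$$G^\sharp(u)=\langle u\rangle\langle u,c\rangle G(u).\tag{A}$$
*Conversely, if (P) and (A) hold with $c=iQ/2$, then $W$ is modular, with $P=e^{\pi Qp}$ and $\hat P=e^{\pi Qq}$.*

**Proof:** First suppose that a unitary $\hat g(q)\otimes g(p)$ commutes with $W$. It commutes with $\chi$ and with $X_s\otimes1$. So it commutes with all $F_s(A)$, and hence with all $\langle u,A\rangle$. This says that $\hat g(x+u)g(y-u)=\hat g(x)g(y)$, so $g$ is a multiple of a character.

The $Y_u$ are group-like for the second leg and the $X_u$ for the first. Hence $P$ is a function of $p$, and $\hat P$ is a function of $q$. By the previous remark, $\tau'_t=\operatorname{Ad}Y_{Qt}$ for some $Q\in\mathbb R$.

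Define anti-automorphisms by
$$R_0(Y_u)=Y_{-u},\quad R_0(X_u)=\langle u\rangle^{-1}X_uY_{-u},\qquad \hat R_0(X_u)=X_{-u},\quad\hat R_0(\langle u,p-q\rangle)=Y_u.$$
Then $\hat R_0\otimes R_0$ fixes $\chi$ and sends $\langle u,A\rangle$ to $\chi^{-1}\langle u,A\rangle\chi$. So it fixes $W$. Now $R$ and $\hat R$ differ from $R_0$ and $\hat R_0$ by conjugation with functions of $p$ and of $q$ respectively. The first remark gives $R=\operatorname{Ad}Y_s\circ R_0$ for some $s\in\Gamma$. From the commutation rules,
$$R\big((\omega\otimes\iota)(\chi^{-1}\langle u,A\rangle)\big)=\langle u,s\rangle\langle u\rangle^{-1}(\omega\otimes\iota)(\langle u,A\rangle\chi).$$

Let $\omega$ be given by two vectors in $C_c^\infty(\Gamma)$, and $\mu$ by two vectors in $\mathcal G$. Then $\phi(u)=(\omega\otimes\mu)(\langle u,A\rangle\chi)$ lies in $C_c^\infty(\Gamma)$, and
$$\mu\tau'_{i/2}((\omega\otimes\iota)W)=\int G(u)\langle u,iQ/2\rangle\phi(u)\,du,$$
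$$\mu R((\omega\otimes\iota)W^*)=\int G^\sharp(u)\langle u,s\rangle\langle u\rangle^{-1}\phi(u)\,du.$$
The family of these $\phi$ has no common zero and is stable under multiplication by characters. So (A) holds, with $c=iQ/2-s$.

For the converse, note that $W$ commutes with $X_s\otimes Y_s$, and so with $\hat P\otimes P$. Let $\top$ denote transposition and put $\widetilde W=(\top\otimes R_0)(W^*)$, which is unitary. The last two formulas with $s=0$ give the modularity relation on cores for $P^{\pm1}$, and hence in general. ∎

Next we write (P) as an integral identity.

**2.5 Proposition.** *Let $F:\Gamma\to\mathbb T$ satisfy (I), and let $\operatorname{Im}c=Q/2>0$. Assume that $F$ extends holomorphically to $0<\operatorname{Im}z<Q/2$, with polynomial growth on $0\le\operatorname{Im}z\le y$ for each $y<Q/2$. Assume also that $G$ is the boundary value from above of*
$$G(u)=\kappa\langle u\rangle^{-1}F(c-u),\qquad\kappa\ne0.\tag{2.2}$$
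*Then (P) holds if and only if, for $0<\operatorname{Im}w<\operatorname{Im}u<Q/2$,*
$$G(u)F(x+u)\overline{F(x)}=\int G(w)G(u-w)\langle w\rangle\langle w,x\rangle\,dw.\tag{B}$$
*The right hand side is holomorphic for $-Q/2<\operatorname{Im}x<Q/2-\operatorname{Im}u$.*

**Proof:** By (I), we have $F(z)=\zeta\langle z\rangle\overline{F(-\bar z)}$ in the strip. So, up to polynomial factors,
$$|F(t+iy)|\lesssim\min(1,e^{-2\pi ty}),\qquad |G(t+iy)|\lesssim\min(e^{2\pi ty},e^{\pi Qt}).$$
This gives the last statement.

Take the matrix coefficient of (2.1) between $\xi,\eta\in\mathcal G$, and put $\theta_u(x)=\overline{\xi(x)}\eta(x+u)$. On the left we get
$$\int_{\operatorname{Im}u=\varepsilon}\langle u,s\rangle\,G(u)\int F(x+u)\overline{F(x)}\theta_u(x)\,dx\,du.$$
To justify this, first replace $F\eta$ by $(F\eta)(\cdot+i\delta)$, and then let $\delta\to0$. Since $\langle w,p+q\rangle\langle u-w,p\rangle=\langle w\rangle X_wY_u$, on the right we get
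$$\int_{\operatorname{Im}u=\varepsilon}\langle u,s\rangle\int G(w)G(u-w)\langle w\rangle\hat\theta_u(w)\,dw\,du.$$
These agree for all $s,\xi,\eta$ exactly when (B) holds. ∎

In (B), substitute $z=c-u$, replace $w$ by $u-w$ and $x$ by $-x$, and use (I) and (2.2). This gives the equivalent form
$$\frac{F(z)F(x)}{F(x+z-c)}=\int F(z+w)G(w)\langle w,x\rangle\,dw,\qquad 0<\operatorname{Im}w<Q/2-\operatorname{Im}z.\tag{B$'$}$$

## 3. The functions of type A, D and E

**3.1 Definition.** Let $X$ be a simply laced Dynkin diagram, possibly the empty diagram $A_0$. Let $K$ be the weight lattice modulo the root lattice, with Gaussian $e^{i\pi(\varpi,\varpi)}$. We define $Q>0$ and elements $\gamma_j=(it_j,e_j)$ of $\Gamma_{\mathbb C}$.

*Type $A_{N-1}$.* Let $e_1=-e_2$ be the class of the first fundamental weight. Choose $t_1,t_2$ with positive real parts and $t_1t_2=1/N$. We require that $t_2=\bar t_1$, or that $N\le2$ and both are real. Put
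$$Q=t_1+t_2,\qquad H(w)=\prod_{j=1}^2(1-\langle\gamma_j,w\rangle)^{-1}.$$

*Types $D_{n+2},E_6,E_7,E_8$.* Let $(p_1,p_2,p_3)$ be $(n,2,2)$, $(3,3,2)$, $(4,3,2)$ or $(5,3,2)$. Let $e_j$ be the class of the fundamental weight $\varpi_j$ at the end of the arm with $p_j-1$ nodes. Put $Q^2=\sum1/p_j-1$ and $t_j=1/(p_jQ)$. The element $\gamma_0=p_j\gamma_j$ does not depend on $j$, and we put
$$H(w)=(1-\langle\gamma_0,w\rangle)\prod_{j=1}^3(1-\langle\gamma_j,w\rangle)^{-1}.$$

In all cases let $c=iQ/2$ and $g(w)=\langle c,w\rangle H(w)$. For small $\delta>0$, define
$$F_X(x)=\exp f(x),\qquad f(x)=-|K|^{-1/2}\int_{\operatorname{Im}w=-\delta}g(w)\langle w,x\rangle\,\frac{dw}{w}.$$

Observe that $H$ is the Hilbert series of $\mathbb C[x_1,x_2]$ or of $\mathbb C[x_1,x_2,x_3]/(\sum x_j^{p_j})$. So, for large $\operatorname{Re}w$, we have $H(w)=\sum_\beta m(\beta)\langle\beta,w\rangle$ with integers $m(\beta)\ge0$.

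**3.2 Lemma.**

i) *The $e_j$ generate $K$, and the family $(\gamma_j)$ is stable under $\gamma\mapsto-\bar\gamma$.*

ii) *$2c=\gamma_1+\gamma_2$ in type $A$, and $2c=\gamma_1+\gamma_2+\gamma_3-\gamma_0$ otherwise.*

iii) *$\langle\gamma_j\rangle=-\langle\gamma_j,c\rangle$.*

iv) *$\langle\gamma_j,w\rangle=1$ for all $j\ne i$ if and only if $w\in\mathbb Z\gamma_i$.*

**Proof:** Type $A$ is immediate from $\langle e_1\rangle=-e^{-i\pi/N}$.

In the other types, the simple roots give the relations $p_je_j=e_1+e_2+e_3$, and $-1$ acts on $K$ as a diagram automorphism. This gives i) and ii). Inverting the Cartan matrix, we find
$$(\varpi_i,\varpi_j)=t_it_j+\delta_{ij}(1-1/p_i),\qquad|K|=p_1p_2p_3Q^2.$$
This gives iii), and also $\langle\gamma_i,\gamma_j\rangle=1$ for $i\ne j$.

Now let $\langle\gamma_j,w\rangle=1$ for $j\neq i$. By ii), $\langle2c,w\rangle=\langle\gamma_i,w\rangle$, and this is a $p_i$-th root of unity. So the first coordinate of $w$ is an integer multiple of $it_i$. After subtracting a multiple of $\gamma_i$, we have $w\in K$, and $w$ is orthogonal to all $e_j$. Hence $w=0$. ∎

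It follows that $g$ is even, that $\overline{g(w)}=g(\bar w)$, and that $g$ decays like $e^{-\pi Q|\operatorname{Re}w|}$. Its only pole on $\Gamma$ is $0$, where $g(w)\sim|K|/(4\pi^2w^2)$.

**3.3 Proposition.** *The function $F=F_X$ has the following properties.*

i) *It is meromorphic on $\Gamma_{\mathbb C}$. Its poles are the points $c+\beta$ and its zeros the points $-c-\beta$, both of order $m(\beta)$.*

ii) *$F(x)-1$ decays exponentially as $\operatorname{Re}x\to-\infty$ in a sector $|\operatorname{Im}x|\le\varepsilon|\operatorname{Re}x|$.*

iii) *For each $\gamma=\gamma_i$ we have $F(x)=F(x+\gamma)\big(1-\langle\gamma,x+c\rangle^{-1}\big)$.*

iv) *$|F|=1$ on $\Gamma$, and (I) holds.*

**Proof:** In the integral for $f'$, insert the expansion of $g$ at $+\infty$ up to any order. The term $m(\beta)\langle c+\beta,w\rangle$ gives a simple pole at $-c-\beta$ with residue $m(\beta)$. The other end gives the residue $-m(\beta)$ at $c+\beta$. This proves i).

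For ii), bend the two ends of the contour slightly downwards.

For iii), take $\operatorname{Re}x\ll0$. In the integral for $f(x)-f(x+\gamma)$, the function $g$ is replaced by $h(w)=g(w)(1-\langle\gamma,w\rangle)$. By 3.2, we have $h(w-\gamma)=\langle c,\gamma\rangle^{-1}h(w)$. The poles of $h$ are the multiples of $\gamma$, and the residue at $0$ is $|K|t_i/2\pi$. Moving the contour down, we get
$$f(x)-f(x+\gamma)=-\sum_{k\ge1}\frac1k\langle\gamma,x+c\rangle^{-k}.$$

For iv), the symmetries of $g$ give $\bar f=-f$ on $\Gamma$. They also show that $f(x)+f(-x)$ is a sum of residues at the points of $K$. So $F(x)F(-x)\langle x\rangle^{-1}$ depends only on the second coordinate of $x$. By iii) and 3.2 iii), it is invariant under all $\gamma_j$. Hence it is constant. ∎

The next proof follows the usual method for integrals of this kind (cf. [F-K-V]). In types $D$ and $E$ the shifts are commensurable, so we conclude with Liouville's theorem.

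**3.4 Proposition.** *Let $F=F_X$. Define $G$ by (2.2), with $\kappa$ chosen so that the residue at $0$ is $\varrho$. Then (B$'$) holds for $x\in\Gamma$ and $0<\operatorname{Im}z<Q/2$.*

**Proof:** By analyticity, we may take $\operatorname{Im}z$ close to $Q/2$. Call the integral $I(x)$. Up to constants and exponentially small relative errors, the integrand equals $\langle w,x-c\rangle$ at $-\infty$ and $\langle w,x+z\rangle$ at $+\infty$. So $I$ is holomorphic for $-\operatorname{Im}z<\operatorname{Im}x<Q/2$. It continues a fixed distance beyond both edges, with only simple poles at $-z$ and $c$.

Bending the ends of the contour downwards continues $I$ to a left sector. There $I(x)\to F(z)$, by the residue at $0$. Bending them upwards continues $I$ to a right sector. There $I(x)=O(|\langle c-z,x\rangle|)$, by the residue at $c-z$.

Let $\gamma=\gamma_i$. From 3.3 iii) we get
$$G(w)(1-\langle\gamma,w\rangle)=\langle\gamma\rangle\langle\gamma,w\rangle G(w+\gamma).$$
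With $U(w)=F(z+w)G(w)$, this gives
$$U(w)(1-\langle\gamma,w\rangle)=\langle\gamma\rangle\,U(w+\gamma)\big(\langle\gamma,w\rangle-\langle\gamma,z+c\rangle^{-1}\big).$$
This function has no poles between the contour and its translate by $-\gamma$. Indeed, $F(z+w)$ has no poles below the contour, and $G(w+\gamma)$ has none above the translate. Multiply by $\langle w,x\rangle$, integrate, and shift the contour on the right hand side. For $x$ in the left sector we obtain
$$I(x)\big(1-\langle\gamma,x+z\rangle^{-1}\big)=I(x+\gamma)\big(1-\langle\gamma,x+c\rangle^{-1}\big).$$

So $J(x)=I(x)F(x+z-c)/F(x)$ is periodic under every $\gamma_i$, and hence under $2c=iQ$. The two poles of $I$ cancel in $J$. Thus $J$ is holomorphic on a closed strip of width $Q$, whose lower edge lies just below $\operatorname{Im}x=-\operatorname{Im}z$. It is bounded at both ends of this strip. Therefore $J$ is constant on each component, and equal to its limit $F(z)$. ∎

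**3.5 Theorem.** *Every $F_X$ is admissible.*

**Proof:** By (I) and 3.3 ii), $F=F_X$ has no non-zero period. Integrate (B$'$) against $\theta\in\mathcal G$ and let $\operatorname{Re}z\to-\infty$. This gives $\int F\theta=\int G\hat\theta$. So the boundary value of $G$ is the inverse Fourier transform of $F$, and (P) follows from 2.5.

By (2.2) and (I), the function $G^\sharp(u)=\overline{G(-\bar u)}$ is a constant multiple of $\langle u\rangle\langle u,c\rangle G(u)$. Both have residue $\varrho$ at $0$. So (A) holds, and 2.4 applies. ∎

## 4. The Haar weights and the scaling constant

By 2.3, the von Neumann algebra is all of $\mathcal B(\mathcal H)$. In this situation the Haar weight is a trace with a density. This is the method of [VD], which was put in general form in [W4].

**4.1 Theorem.** *Let $F=F_X$. Then $(\mathcal B(\mathcal H),\Delta)$ is a locally compact quantum group, with right Haar weight*
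$$\psi(T)=\operatorname{Tr}(e^{\pi Qq}\,T\,e^{\pi Qq}).$$
*Its scaling group satisfies $\psi\circ\tau_t=e^{2\pi Q^2t}\psi$.*

**Proof:** The weight $\psi$ is normal, faithful and semi-finite. Because $W$ commutes with $\hat P\otimes P$, modularity gives
$$(\hat Px\otimes u|W|\xi\otimes y)=(\overline{\hat P\xi}\otimes u|\widetilde W|\bar x\otimes y),\qquad x,\xi\in D(\hat P).$$
Sum the squared moduli over orthonormal bases of vectors $x$ and $y$, with the first basis adapted to the spectral subspaces of $\hat P$. For $T=|\xi\rangle\langle\xi|$ we find
$$\psi((\iota\otimes\omega_u)\Delta(T))=\|\hat P\xi\|^2\|u\|^2=\psi(T)\|u\|^2 .$$
Any positive operator of finite weight is a sum of such operators $T$. So $\psi$ is right invariant, and $\psi\circ R$ is left invariant.

The modular group of $\psi$ is $\sigma_t=\operatorname{Ad}\hat P^{2it}$, and $\Delta\sigma_t=(\sigma_t\otimes\tau'_t)\Delta$. By [K-V], the scaling group is characterized by $\Delta\sigma_t=(\sigma_t\otimes\tau_{-t})\Delta$. So $\tau_t=\operatorname{Ad}Y_{-Qt}$, and the last formula follows. ∎

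**4.2 Remark.** The quantum group of type $E_8$ is not isomorphic to one of type $A_0$. An isomorphism would preserve $Q$, the scaling group, and the Haar weight up to a scalar. So it would be implemented by a Weyl operator. It must send the group-like $Y_u$ to group-like elements, so this operator is some $Y_s$. But $\operatorname{Ad}Y_s$ preserves both comultiplications, so they would be equal. Then the two functions would be proportional, and their poles show that they are not.

## 5. The analytic structure of an admissible function

From now on, $F$ is any admissible function.

**5.1 Proposition.** *After a trivial change, $c=iQ/2$ with $Q>0$, and the assumptions of 2.5 hold with $|\kappa|=1$. The function $F$ is holomorphic and has no zeros on $|\operatorname{Im}z|<Q/2$. Put*
$$D_\alpha(x)=e^{2\pi\alpha x}|F(x+i\alpha)|^2,\qquad N(\alpha)=e^{-i\pi Q\alpha-2\pi i\alpha^2}G(2i\alpha).$$
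*Then, for $0<\alpha<Q/4$,*
$$N(\alpha)D_\alpha(x)=\int D_{Q/2-\alpha}(v)\langle v,x\rangle\,dv.\tag{5.1}$$

**Proof:** Write $c=c_0+iQ/2$ with $c_0\in\Gamma$. Replacing $F(x)$ by $F(-x)$ if necessary, we have $Q\ge0$. By (I),
$$G^\sharp(u)=\zeta^{-1}\langle u\rangle\,(F*\langle\cdot\rangle^{-1})(u).$$
So by (A), the distribution $\langle u,c\rangle G(u)$ is tempered. Its Fourier transform is $\kappa^{-1}\langle x\rangle G(-x)$ for some $\kappa\in\mathbb T$. If $Q>0$, the Paley–Wiener theorem now gives the extension of $F$ required in 2.5, together with (2.2).

Suppose that $Q=0$. Then (2.2) shows that $G$ is a function of modulus one, and the proof of 2.5 can be carried out on $\Gamma$ itself. Take moduli in the resulting identity and let $u\to0$. We get $|\hat\theta(0)|\le\|\hat\theta\|_1$ for all $\theta=\bar\xi\eta$ with $\xi,\eta\in\mathcal G$. This fails when $\hat\theta$ is a narrow Gaussian. So $Q>0$.

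By (B), $\bar F(x)$ is the quotient of a holomorphic function by $G(u)F(x+u)$. Varying $u$, we see that $\bar F$ extends holomorphically to a neighbourhood of $0\le\operatorname{Im}x<Q/2$. Its product with $F$ is $1$. By reflection, $F$ is holomorphic without zeros on the symmetric strip.

In (B), take $u=2i\alpha$ and $w=v+i\alpha$, and replace $x$ by $x-i\alpha$. By (A),
$$G(u-w)=G(-\bar w)=\overline{\langle w\rangle\langle w,c\rangle G(w)}.$$
So $D_\alpha(x)$ is a constant multiple of $\int\rho(v)\langle v,x-c_0\rangle\,dv$, with $\rho>0$. Hence $D_\alpha$ attains its maximum only at $c_0$. It is even by (I), so $2c_0=0$, and a trivial change makes $c_0=0$. Keeping track of the constants then gives (5.1). ∎

We need a standard estimate.

**5.2 Lemma.** *Let $h$ be harmonic near $|z|\le r$, with $h(\bar z)=-h(z)$. Suppose that $h\le C$ on the upper half disc, where $C\geq0$. Let $L$ be either $h(ir/2)$ or $r\,\partial_yh(0)$. Then $|h|\le C'(C+|L|)$ on $|z|\le r/2$, with $C'$ universal.*

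**Proof:** Both choices of $L$ are integrals of $h(re^{i\theta})$ over $0<\theta<\pi$ against a kernel comparable to $\sin\theta$. This bounds $\int|h(re^{i\theta})|\sin\theta\,d\theta$. For $|z|\le r/2$, the value $h(z)$ is the integral against a kernel bounded by a multiple of $\sin\theta$. ∎

**5.3 Proposition.** *$F(z)\to1$ as $\operatorname{Re}z\to-\infty$, uniformly on closed substrips of $|\operatorname{Im}z|<Q/2$.*

**Proof:** Let $G_\pm$ be the inverse Fourier transforms of the restrictions of $F$ to $\pm\operatorname{Re}x>0$. Then $G_-$ is holomorphic in the upper half plane, with $|G_-(u)|\le C/\operatorname{Im}u$. The distribution $G_+=G-G_-$ is a boundary value from both sides, so it is holomorphic across $\Gamma$. In particular, $N(\alpha)\le C/\alpha$.

For $|\operatorname{Re}x|\le1$ we have $D_\alpha(x)=1+O(\alpha)$. Subtract (5.1) from its value at $0$ and average over these $x$. For every neighbourhood $V$ of $0$ in $\Gamma$, this gives
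$$\int_{\Gamma\setminus V}|G(v+i\alpha)|^2e^{-\pi Qv-2\pi\alpha v}\,dv\le C_V\,\alpha N(\alpha)\le C_V'.\tag{5.2}$$
We draw two conclusions.

First, $e^{-\pi Qv/2}G(v)$ is square integrable away from $0$. So every weak$^*$ limit point of $F_s$, as $s\to-\infty$ in $\mathbb R$, has spectrum in $\{0\}$ and is a constant $g$. By (2.1), $g=g^2$.

Second, $\alpha N(\alpha)$ does not tend to $0$. Otherwise $G$ would be supported at $0$, and $F$ would be constant. So the Abel means $\alpha G_-(2i\alpha)$ do not tend to $0$, and $F_s$ does not tend weak$^*$ to $0$.

The set of limit points is connected, so it is $\{1\}$. As $|F|=1$, we get $F_s\to1$ in $L^2_{loc}$.

Split $G$ by a smooth cut-off into a part supported in $\operatorname{Re}v\le-1$ and a part supported in $\operatorname{Re}v\ge-2$. Fix $y<Q/2$. By (5.2), the first part contributes a bounded function on $0\le\operatorname{Im}z\le y$. The second contributes a bounded function on $\Gamma$ with spectrum bounded below, and so a bounded function on this strip as well. Hence $F_s\to1$ locally uniformly in the open upper strip. Lemma 5.2, applied to $\log|F_s|$, and reflection give the result. ∎

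**5.4 Proposition.** *For some $\delta>0$, the function $G$ extends to $\operatorname{Im}w\ge-\delta$ with at most exponential growth. Its only pole there is a simple pole at $0$, with residue $\varrho$.*

**Proof:** Put $\nu(s)^2=\int_{|\operatorname{Re}x|\le1}|F(x+s)-1|^2dx$ for $s\in\mathbb R$. It is enough to show that $\nu$ decays exponentially at $-\infty$. Then $G_-$ extends as claimed. The function $G_+$ is $O(e^{C|w|}|\operatorname{Im}w|^{-n})$ on both sides of $\Gamma$ for some $n$, and hence $O(e^{C|w|})$.

Suppose that $\nu$ does not decay exponentially. Maximize $\nu(s)e^{-|s-\sigma|/k}$, for a suitable very negative $\sigma$. We find $s_k\to-\infty$ with
$$\nu(s)\le\nu(s_k)e^{|s-s_k|/k}\quad\text{for all }s.$$
Put $\varepsilon_k=\nu(s_k)$, which tends to $0$, and $f_k=(F_{s_k}-1)/\varepsilon_k$. Along a subsequence, $f_k\to g$ weakly in $L^2_{loc}$ and $|f_k|^2dx\to\mu$ vaguely. Both limits are translation bounded, and $\mu\ne0$.

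Write
$$\mathcal L(h)=F(q)^{-1}h(p)F(q)-h(p)-h(p+q),\qquad T_k=f_k(p+q)f_k(p).$$
By (2.1), $\mathcal L(f_k)=\varepsilon_kT_k$. As $\varepsilon_k|f_k|^2=-f_k-\bar f_k$, we also have $\mathcal L(|f_k|^2)=-T_k-T_k^*$.

For $\xi,\eta\in\mathcal G$, write $(\xi|\mathcal L(h)\eta)=\int h\rho$. The function $\rho$ is continuous. It decays exponentially, because $F$ has at most exponential growth on a strip, by 5.3 and (I). The family of these $\rho$ is translation invariant. Their Fourier transforms have no common zero. Indeed, $\mathcal L(\langle u,\cdot\rangle)=0$ would mean
$$F(x+u)/F(x)=1+\langle u\rangle\langle u,x\rangle,$$
which contradicts 5.3 for $u\in\Gamma$. By Wiener's theorem, no non-zero translation bounded measure annihilates all $\rho$.

The first equation gives $\mathcal L(g)=0$, so $g=0$. Then $(\xi|T_k\eta)\to0$, and the second equation gives $\mu=0$. This is a contradiction. ∎

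We come to the main step.

**5.5 Theorem.** *There are $d>0$ and $\gamma\in\Gamma_{\mathbb C}$ of height $d$ such that*
$$F(x)=F(x+\gamma)\big(1+\langle\gamma\rangle^{-1}\langle\gamma,x\rangle^{-1}\big).\tag{5.3}$$
*The function $F$ is meromorphic on $\Gamma_{\mathbb C}$ and tends to $1$ at $-\infty$ on every horizontal strip. On $|\operatorname{Im}z|<Q/2+d$, its only pole is $c$ and its only zero is $-c$, and both are simple.*

**Proof:** Consider the following property of a number $\lambda\ge0$. The function $F$ is meromorphic on $|\operatorname{Im}z|<Q/2+\lambda$, has no zeros or poles there other than $\pm c$, and tends to $1$ at $-\infty$ uniformly on closed substrips. It holds for $\lambda=0$. Let $d$ be the supremum of all such $\lambda$.

Take $\delta<Q/2$ as in 5.4, with $\delta<d$ if $d>0$. Integrate (B$'$) against $\theta\in\mathcal G$, move the contour below $0$, and continue in $z$. With $u=c-z$ we get
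$$F(z)\int\Big(\frac{F(x)}{F(x-u)}-1-\epsilon\,\langle u\rangle^{-1}\langle u,x\rangle\Big)\theta(x)\,dx=\int_{\operatorname{Im}w=-\delta}F(z+w)G(w)\hat\theta(w)\,dw.\tag{5.4}$$
Here $\epsilon=0$ for $\operatorname{Im}u>-\delta$ and $\epsilon=1$ for $\operatorname{Im}u<-\delta$. The extra term is the residue at $w=u$.

*Suppose that $d$ is finite.* Both integrals in (5.4) are holomorphic up to $\operatorname{Im}z=Q/2+d+\delta$. As $\operatorname{Re}z\to-\infty$, both tend to $\int(F-1)\theta$, which we can take to be non-zero. So $F$ extends meromorphically to this height and still tends to $1$. By (I), it has finitely many zeros and poles on closed substrips.

There are no new zeros in the upper half plane. At such a zero the right hand side of (5.4) would vanish for all $\theta$, which is impossible. At a new pole $z=c+\gamma$, the bracket in (5.4) vanishes identically in $x$.

If $d=0$, then $\epsilon=0$, and the vanishing of the bracket says that $\gamma$ is a period of $F$. By (I) and 5.3, this forces $\gamma=0$. So the property holds for some $\lambda>0$, a contradiction. Hence $d>0$, and by the definition of $d$ there is a pole with $\operatorname{Im}\gamma=d$. Now $\epsilon=1$, and the vanishing of the bracket is (5.3). This equation continues $F$ to all of $\Gamma_{\mathbb C}$, with the stated limit. The pole at $c$ is simple by 5.4 and (2.2).

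*Suppose that $d=\infty$.* Undo the substitution that led from (B) to (B$'$). Then (5.4) shows that, for $\operatorname{Im}u<0$, formula (B) holds with $F(x+u)/F(x)-1-\langle u\rangle\langle u,x\rangle$ in place of $F(x+u)\overline{F(x)}$, and with the contour between $u$ and $0$. The computation that gave (5.1) now gives
$$N(\alpha)\big(D_\alpha(x)-2\cosh2\pi\alpha x\big)=\int D_{Q/2-\alpha}(v)\langle v,x\rangle\,dv,\qquad\alpha<0.$$
The function $N$ is real by analytic continuation from (5.1). It has no zeros or poles for $\alpha<0$, and $N(\alpha)\sim|K|^{1/2}/4\pi\alpha$ at $0$. So $N(\alpha)<0$, and $2\cosh2\pi\alpha x-D_\alpha(x)$ is positive definite. Its value at $0$ is at most $2$, so
$$D_\alpha(x)\le2\cosh2\pi\alpha x+2 .$$
Therefore $\log|F(z)|\le C(1+|z|^2)$ in the lower half plane.

On the component of $0$, the function $h(z)=\log|F(z)(z-c)/(z+c)|$ is harmonic everywhere, and $h(\bar z)=-h(z)$. By 5.2 it is a polynomial. It tends to $0$ at $-\infty$ on each horizontal line, so it vanishes. But (I) gives $h(t+iy)\sim-2\pi ty$ as $t\to+\infty$. This is a contradiction. ∎

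## 6. The classification

Let $m(\beta)$ be the order of the pole of $F$ at $c+\beta$, counted negatively for a zero. This is also the order of the pole of $G$ at $-\beta$. In this section we call $\beta$ a *pole* when $m(\beta)>0$. By 5.5,
$$m(0)=1,\qquad m(-2c)=-1,\qquad m(\beta)=0\ \text{ for all other }\beta\text{ with }-Q-d<\operatorname{Im}\beta<d.\tag{6.1}$$
By (I) and reflection, $m(-\bar\beta)=m(\beta)$.

By (5.3), $m(\beta)-m(\beta-\gamma)$ is the indicator function of the set where $\langle\gamma,\beta\rangle=-\langle\gamma\rangle\langle\gamma,c\rangle^{-1}$. At $\beta=0$ this difference is at least $1$. Hence
$$\langle\gamma\rangle=-\langle\gamma,c\rangle,\tag{6.2}$$
$$m(\beta)-m(\beta-\gamma)=1_\Lambda(\beta),\qquad\Lambda=\{\beta\mid\langle\gamma,\beta\rangle=1\}.\tag{6.3}$$
Formulas (6.1) and (6.3) determine $m$. In particular, all non-zero poles have height at least $d$.

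The next lemma is the source of the discrete parameters.

**6.1 Lemma.** *Let $\beta\ne0$ be a pole that is not a sum of two or more non-zero poles. Then $\langle\beta\rangle=-\langle\beta,c\rangle$. If $\operatorname{Im}\beta\ne Q/2$, then $m(\beta)=1$.*

**Proof:** On each horizontal line in the lower half plane, both $G$ and $G^\sharp$ decay exponentially. We have
$$F(x)-1=\int_{\operatorname{Im}w=-\delta}G(w)\langle w,x\rangle\,dw,$$
and likewise for $1/F$ and $G^\sharp$. Moving the contour down gives asymptotic expansions of $F$ and $1/F$ at $-\infty$. Their terms are polynomial multiples of $\langle\beta',x\rangle^{-1}$, where $\beta'$ runs over the poles.

The product of the two expansions is $1$. So, by the assumption on $\beta$, the two terms belonging to $\beta$ are opposite. Thus
$$G+G^\sharp=(1+\langle w\rangle\langle w,c\rangle)\,G$$
is holomorphic at $w=-\beta$. The first factor must therefore vanish at $-\beta$, to order at least $m(\beta)$. Its zero is simple if $\operatorname{Im}\beta\neq Q/2$. ∎

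**Proof of theorem 1.1:** One implication is 3.5 together with 4.1. For the other, write $\gamma=(ib,e)$, so that $\operatorname{Re}b=d$. Let $r$ be the order of $e$. Equation (6.2) reads
$$\langle e\rangle=-e^{-i\pi b(Q-b)}.$$
Taking moduli, we see that $b$ is real or $d=Q/2$.

The first coordinates of the elements of $\Lambda$ form the group $(i/rb)\mathbb Z$, and $\Lambda\cap K=e^\perp$. Put $\eta=\gamma-2c$, which has height $d-Q$. By (6.1) and (6.3),
$$\Lambda\cap\{0\le\operatorname{Im}\beta<d\}=\begin{cases}\{0\}&\text{if }d<Q,\\ \{0,\eta\}&\text{if }d\ge Q.\end{cases}\tag{6.4}$$
There are three cases.

*Case 1: $d<Q$.* By (6.4), $e^\perp=0$. So $K$ is cyclic of order $N=r$, and $\Lambda=\mathbb Z\gamma'$ with $\gamma'=(i/Nb,e')$. By (6.3), the poles are the points $j\gamma+k\gamma'$ with $j,k\ge0$. The points where $m<0$ are the $-j\gamma-k\gamma'$ with $j,k\ge1$.

The highest of these last points must be $-2c$. So $\gamma+\gamma'=2c$, which means that $e'=-e$ and $Q=b+1/Nb$. Then $\langle e\rangle=-e^{-i\pi/N}$. Finally, $-\bar\gamma$ is a pole of height $d$, so it equals $\gamma$ or $\gamma'$. These are exactly the data of type $A_{N-1}$, with $\gamma_1=\gamma$.

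*Case 2: $d=Q$.* Now $b=Q$, $\eta=(0,e)$ and $\langle e\rangle=-1$. By (6.4), $e^\perp=\{0,e\}$. So $r=2$ and $|K|=4$. Take $e'\notin\{0,e\}$. Then $\gamma'=(i/2Q,e')$ lies in $\Lambda$, so (6.4) gives $1/2Q\ge Q$.

Among the poles whose second coordinate lies outside $\{0,e\}$, the point $\gamma'$ has the least height. So 6.1 applies to it, and gives
$$\langle e'\rangle=e^{i\pi(n+2)/4},\qquad n=1/Q^2\ge2.$$
As $\langle e'\rangle^8=\langle e',e'\rangle^4=1$, the number $n$ is an integer. Since $\langle2e'\rangle=(-1)^n$, we have $2e'=0$ for $n$ even and $2e'=e$ for $n$ odd. These are the data of type $D_{n+2}$, with $\gamma_1=\gamma$.

*Case 3: $d>Q$.* Now $b$ is real. By (6.4), $e^\perp=0$, so $K$ is cyclic of order $r$, and $\Lambda=\mathbb Z\eta$. The height of $\eta$ is
$$y=b-Q=1/rb,$$
and $2y\ge b$. So $yQ=1/r-y^2$ satisfies $0<yQ\le1/2r$.

By (6.3), $2\eta$ is a pole. Its height is less than $2d$, so 6.1 applies. It gives $\langle\eta\rangle^4=-\langle\eta,c\rangle^2$. It also gives $2\eta\ne\gamma$, for otherwise $m(2\eta)=2$. On the other hand, (6.2) is equivalent to $\langle\eta\rangle\langle\eta,c\rangle=-1$. Together, these give
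$$-1=\langle\eta,c\rangle^6=e^{-6\pi iyQ}.$$
So $6yQ$ is an odd integer.

If $yQ=1/2$, then $r=1$ and $y=Q$, so $\gamma=2\eta$, which was excluded. Therefore $yQ=1/6$ and $r\le3$. From $y^2=1/r-1/6$ we find
$$Q^2=\tfrac16,\ \tfrac1{12},\ \tfrac1{30}\qquad\text{and}\qquad bQ=\tfrac13,\ \tfrac14,\ \tfrac15\qquad\text{for }r=3,2,1.$$
The Gaussian on $K$ is fixed by (6.2). These are the data of types $E_6$, $E_7$ and $E_8$, with $\gamma_1=\gamma$.

In each case we have found a diagram $X$ for which $F$ and $F_X$ both satisfy (5.3) and (6.1). The quotient $F/F_X$ is periodic under $\gamma$, and holomorphic on a strip of width greater than $d$. So it is entire. It tends to $1$ at $-\infty$ and, by (I), to a constant at $+\infty$. Hence $F=F_X$. ∎

## 7. Conclusions and perspectives

The $az+b$-group of [W3] is the case $A_{2n-1}$ with $t_1=t_2$, after complex conjugation, which inverts the scaling constant. Here $Q^2=2/n$, and 4.1 gives the factor $e^{-4\pi t/n}$ found in [VD]. The theorem shows that the bicharacter on $\mathbb Z_{2n}$ cannot be replaced by an inequivalent one.

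The unitary of the $ax+b$-group in [W-Z] is not literally of the form (1.1), but its parameters occur in the series $D$. Put $\theta=2\pi Q^2=2\pi/n$. The Gaussian on $K$ is real exactly when $n\equiv2\pmod4$. For $n=4k+6$ we get $\theta=\pi/(2k+3)$ and $\langle e'\rangle=(-1)^k$. These are the parameter and the sign of [W-Z], and the scaling factor $e^{\theta t}$ is the one computed in [VD]. Our construction works for every $n\ge2$.

The occurrence of the Dynkin diagrams is an instance of the McKay correspondence. When $t_1=t_2$ in type $A$, and always in types $D$ and $E$, the series $H$ is the Molien series of a finite subgroup $\mathbb G$ of $SU(2)$, graded by degree and by the characters of $\mathbb G$. The scaling factor is then $e^{8\pi t/|\mathbb G|}$. So the poles of $F$ count the semi-invariants of $\mathbb G$.

Let us also indicate what has not been done. Modularity enters the converse only through (A), and we do not know whether (A) follows from the pentagon identity alone. We have not treated other self-dual groups, such as $\mathbb Z\times\mathbb T$, which underlies the $az+b$-group with a real parameter. Finally, we have classified the multiplicative unitaries. We have compared the resulting quantum groups up to isomorphism only in 4.2.
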